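# Beyond $\ell_p$ Targets: Dimensionality Reduction into Arbitrary Norms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how many dimensions are needed to represent $n$ arbitrary points of $\ell_p$ with constant distortion, when the map may be non-linear and the target may be any normed space. The results fall into two parts.

(a) For $p=1$, we construct point sets that require $\exp((\log n)^{1/4-o(1)})$ dimensions in *every* normed space. This disproves Naor's conjecture that polylogarithmic dimension suffices. We also show that $n^{o(1)}$ dimensions always suffice, even for distortion $1+\varepsilon$. So the polynomial lower bound of Brinkman and Charikar can be avoided by changing the target norm.

(b) For every $1<p<\infty$, the conjectured statement is true: $(\log n)^{O_p(1)}$ dimensions suffice for distortion $1+\varepsilon$. For $p>2$ we prove matching upper and lower bounds on the exponent, and the optimal dimension is $(\log n)^{p/2+o(1)}$. The best previous bounds were $\Omega(\log n)$ and $\exp(O((\log n)^{1-2/p}))$.

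## 1 Introduction

The Johnson–Lindenstrauss (JL) lemma places any $n$ Euclidean points in $O(\log n/\varepsilon^2)$ dimensions with distortion $1+\varepsilon$ [JL84]. Nothing comparable is known in other $\ell_p$ norms. Linear maps need polynomially many dimensions whenever $p\ne2$ [CS02, LMN05], and so do non-linear maps from $\ell_1$ to $\ell_1$ [BC05]. For $1<p<\infty$, $p\neq2$, the best upper bound is stretched exponential in $\log n$ [OAI26].

Silwal, Woodruff and Zhang [SWZ25] get around these barriers by restricting the input. They give a non-linear embedding of non-negative sparse vectors whose dimension is logarithmic in $n$. They ask what else non-linear maps can do, and which other relaxations make dimensionality reduction possible.

In this paper the input is arbitrary, and we relax the *output* by allowing the target to carry a different norm.

**Definition 1.1.** Let $m_p(n,D)$ be the least $m$ such that every set of at most $n$ points in $\ell_p$ embeds with distortion at most $D$ into some normed space of dimension at most $m$.

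This formulation goes back to [JL84]. Every finite metric lies in $\ell_\infty$, and Matoušek [Mat96] showed that $m_\infty(n,D)=n^{\Theta(1/D)}$ for fixed $D$. Naor conjectured that $\ell_1$ behaves very differently, namely that $m_1(n,O(1))\le(\log n)^{O(1)}$ [Nao17, Conjecture 13]. Mendel had earlier suggested that even $O(\log n)$ might suffice [Mat03, Problem 3.5]. This is our first question.

> *(Q1) Does every $n$-point subset of $\ell_1$ embed into some normed space of polylogarithmic dimension? Is the dimension at least subpolynomial?*

For the remaining values of $p$, no polylogarithmic upper bound was known for any target. To our knowledge, no superlogarithmic lower bound was known for arbitrary targets either.

> *(Q2) What is the analogue of the JL lemma in $\ell_p$, $1<p<\infty$, when the target norm is free?*

## 2 Our Contributions

Table 1 summarizes the results. Throughout, $p'=p/(p-1)$, logarithms are natural, $n$ is large, and $C,c>0$ are constants that may change from line to line. Every finite subset of $L_p$ or $\ell_p$ is isometric to a subset of some $\ell_p^d$ [Bal90], so we do not distinguish these spaces.

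| Input | Prior upper bound | Our upper bound | Our lower bound |
|---|---|---|---|
| $p=1$ | $n^{O(1/D)}$ [Mat96] | $n^{o(1)}$ | $\exp((\log n)^{1/4-o(1)})$ |
| $1<p<2$ | $\exp(O((\log n)^{2-p}))$ [OAI26] | $(\log n)^{p'/2+o(1)}$ | – |
| $2<p<\infty$ | $\exp(O((\log n)^{1-2/p}))$ [OAI26] | $(\log n)^{p/2+o(1)}$ | $(\log n)^{p/2-o(1)}$ |

*Table 1: Bounds on $m_p(n,D)$ for fixed $D>1$. In each row the prior lower bound is the volume bound $\Omega(\log n)$.*

### 2.1 Question 1: Subsets of $\ell_1$

**• Polylogarithmic dimension is impossible in every norm.**

**Theorem 2.1.** For every $D\ge1$,
$$\log\big(1+m_1(n,D)\big)\ \ge\ \frac cD\Big(\frac{\log n}{\log\log n}\Big)^{1/4}.$$

In particular, polylogarithmic dimension forces distortion $(\log n)^{1/4-o(1)}$.

**• Subpolynomial dimension is possible.** If the target must be $\ell_1^m$, then $m\ge n^{\Omega(1/D^2)}$ is necessary [BC05]. This bound does not extend to other targets.

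**Theorem 2.2.** For every fixed $\varepsilon>0$, we have $m_1(n,1+\varepsilon)\le n^{O_\varepsilon(\log\log\log n/\log\log n)}$.

### 2.2 Question 2: A JL lemma for $1<p<\infty$

**Theorem 2.3.** Let $1<p<\infty$ and $\eta>0$. For every $0<\varepsilon<1$,
$$m_p(n,1+\varepsilon)\ \le\ C_{p,\eta}\Big(\frac{\log n}{\varepsilon^2}\Big)^{\max(p,p')/2+\eta}.$$

**• The exponent is optimal for $p>2$.**

**Theorem 2.4.** For $2<p<\infty$ and every $D\ge1$,
$$m_p(n,D)\ \ge\ \frac{c_p}{D^{p+2}}\Big(\frac{\log n}{\log\log n}\Big)^{p/2}.$$

Hence $m_p(n,D)=(\log n)^{p/2+o(1)}$ for all fixed $p>2$ and $D>1$.

**• Non-linearity is necessary.** On some $n$-point subsets of $\ell_p$, every linear map into Hilbert space has distortion $\Omega(n^{|1/p-1/2|})$ [LMN05]. By John's theorem, a linear map of constant distortion into any normed space then needs $\Omega(n^{|2/p-1|})$ dimensions. Theorem 2.3 therefore separates linear from non-linear maps, polynomial against polylogarithmic, for every $p\in(1,\infty)\setminus\{2\}$.

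### 2.3 Explicit targets and other input norms

The norm in Theorem 2.3 depends on the data. With a larger exponent, a standard norm can be used. The *top-$k$ norm* of a vector is the average of the $k$ largest absolute values of its coordinates.

**Theorem 2.5.** For $0<\varepsilon<1$, every $n$-point subset of $\ell_p$ embeds with distortion $1+\varepsilon$

1. into $\ell_1^m$ with $m=O_p((\log n/\varepsilon)^{p'+1})$, if $1<p<2$;
2. into $\mathbb R^m$ with the top-$k$ norm, where $m=O_p((\log n/\varepsilon)^{3p+3})$ and $k$ depends only on $n,p,\varepsilon$, if $2\le p<\infty$.

Section 8 also treats the Schatten norms and characterizes the Banach lattices that admit polylogarithmic dimension.

## 3 Technical Overview

### 3.1 Overview: Lower Bounds

The linear problem explains Theorem 2.1. If a bounded operator from $L_1(\{\pm1\}^k)$ to $Y$ is bounded below on the linear functions, then Pisier's bound on the Rademacher projection forces $\log\dim Y=\Omega(\sqrt k)$. But the domain has dimension $2^k$, so discretizing it takes doubly exponentially many points.

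We use only $\exp(O(k^2\log k))$ points. The set is arranged along a binary tree, and each level has a much finer scale than the previous one. A node sees only the linear functions restricted to one subcube. Averaging the increments of an embedding gives a linear map at each node, and each such map is nearly the average of its two children. These local relations are all that the linear argument needs. A tree of depth one gives Theorem 2.4.

### 3.2 Overview: Upper Bounds

An embedding into *some* $m$-dimensional norm is the same as an $m$-dimensional space of functions that contains, for each pair of points, a nearly $1$-Lipschitz function realizing their distance. So the task is a low-rank approximation problem in the Lipschitz norm.

For $1<p<\infty$, duality and interpolation reduce it to bounding the orthogonal projection onto gradients. Known results give $O(\log n)$, which would yield the exponent $p-1$ for $p>2$. We show that, for suitable weights, the projection has norm $O_q(\sqrt{\log n})$ on every $L_q$ with $1<q<\infty$. This gives the exponent $p/2$.

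For $p=1$, a ball around any point grows slowly at most scales. At such a scale we average together the coordinates on which the few nearby net points agree. These local averaging operators are contractions, and they can be glued at a cost of $1+\varepsilon$.

### 3.3 Open Problems

1. Our bounds do not match for $1\le p<2$. Is $m_1(n,O(1))\le\exp((\log n)^{1-c})$? What is the right exponent for $1<p<2$?
2. Does polylogarithmic dimension suffice for subsets of every Banach space of non-trivial type?
3. Our maps depend on the dataset, and the proof of Theorem 2.3 is existential. How fast can such embeddings be computed?

## 4 Related Works

**Embeddings into $\ell_p^m$.** The bounds of [OAI26] in Table 1 hold with target $\ell_p^m$, and we do not improve them for that target. We borrow their fixed-point choice of weights, and Section 8.1 uses their truncated random gradients. Naor and Ren [NR26] proved a $(\log n)^{p/2-o(1)}$ lower bound for the target $\ell_p^m$, $p>2$. Their hard set is Euclidean, so it embeds into $\ell_2^{O(\log n)}$ and cannot give Theorem 2.4.

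**Linear prototypes.** Figiel, Johnson and Schechtman [FJS91] studied lower bounds for operators on $L_1$ that preserve a Euclidean subspace. Hadamard matrices obstruct linear dimensionality reduction in [CS02, LMN05]. Extracting a linear map from an embedding of a net by smoothing goes back to Bourgain [Bou87]. The new point in Lemma 5.1 is that the linearization is carried consistently through a tree of low-dimensional pieces.

**Projections and Riesz transforms.** The entropy computation in Lemma 6.2 is from the work of Gurel-Gurevich, Nachmias and Sachdeva on electrical flows [GNS26]. The weak type $(1,1)$ argument there is the obstacle method of Ouyang, Spector and Stockdale [OSS26], developed for manifolds in [CJLL26] and for graphs in [Wan26]. The duality and interpolation step in Theorem 2.3 follows ideas of Pisier [Pis10]. Section 7 uses the telescoping of ball growth familiar from [FRT04].

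## 5 Lower Bounds for Arbitrary Target Norms

### 5.1 Linearizing along a tree

A *splitting tree* in a normed space $Z$ is a finite rooted tree $\mathcal T$, with root $o$, in which the children of each node are grouped into pairs. Each node $\tau$ carries a linear map $U_\tau:\mathbb R^k\to Z$ with $\|U_\tau z\|\le\|z\|_1$. We require $U_\tau=(U_\alpha+U_\beta)/2$ for each pair $\{\alpha,\beta\}$ of children of $\tau$.

**Lemma 5.1.** Let $\mathcal T$ be a splitting tree of depth $t\ge1$, and let $0<\delta<1/2$. There is a set $X\subset Z$ with $|X|\le|\mathcal T|(k/\delta)^{Ckt}$ and the following property. Suppose $F$ maps $X$ to a normed space $Y$ and
$$\|x-y\|/D\le\|F(x)-F(y)\|\le\|x-y\|\qquad(x,y\in X).$$
Let $\xi$ be any random vector in $\{\pm1\}^k$. Then there are linear maps $L_\tau:\mathbb R^k\to Y$ such that:

(a) $\|L_\tau z\|\le\|U_\tau z\|+\delta\|z\|_\infty$ for all $\tau$ and $z$;

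(b) $\|L_\tau z-(L_\alpha z+L_\beta z)/2\|\le\delta\|z\|_\infty$ for all $z$ and each pair $\{\alpha,\beta\}$ of children of $\tau$;

(c) $\mathbb E\|L_o\xi\|\ge\mathbb E\|U_o\xi\|/D-\delta$.

*Proof.* Set
$$A=\lceil3k/\delta\rceil,\qquad R=2k^2A^2,\qquad Q=2kR^2,\qquad W=k^2QR.$$
For a node $\tau$, let $h_\tau=Q^{-\mathrm{depth}(\tau)}$ and $\Lambda_\tau=(2h_\tau/Q)\mathbb Z^k$. Since $Q$ is even, $h_\tau\mathbb Z^k\subset\Lambda_\tau$. Let $P(\tau)$ consist of the nodes on the path from $o$ to $\tau$, together with their partners. Define
$$X=\Big\{\sum_{\sigma\in P(\tau)}U_\sigma z_\sigma:\ \tau\in\mathcal T,\ z_\sigma\in\Lambda_\sigma,\ \|z_\sigma\|_\infty\le2Wh_\sigma\Big\}.$$
Then $|X|\le|\mathcal T|(2WQ+1)^{k(2t+1)}$. Every point at which we evaluate $F$ below lies in $X$.

Let $\zeta_\sigma$ be independent and uniform in $\Lambda_\sigma\cap[0,Rh_\sigma)^k$. For $b\in\mathbb Z^k$ with $\|b\|_\infty\le W+Q$, put
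$$x_\tau=U_ob+\sum_{\sigma\in P(\tau)}U_\sigma\zeta_\sigma,\qquad \partial_\tau^i(x)=\frac{F(x+h_\tau U_\tau e_i)-F(x)}{h_\tau}.$$
Define the linear map $L_\tau^b$ by $L_\tau^be_i=\mathbb E\,\partial^i_\tau(x_\tau)$. Note that $\|\partial^i_\tau(x)\|\le1$.

We will repeatedly use the following *shift estimate*. Adding $u\in\Lambda_\sigma$ to $\zeta_\sigma$ changes its law by at most $\|u\|_1/(Rh_\sigma)$ in total variation. So it changes the expectation of a function of norm at most $1$ by at most $2\|u\|_1/(Rh_\sigma)$.

We prove (a) and (b) for every $b$, and (c) for some $b$.

**Part (a).** Let $z\in\mathbb Z^k$ with $\|z\|_\infty\le A$. Walk from $0$ to $z$ in $\|z\|_1$ unit steps and apply the shift estimate to each step. This gives
$$\Big\|L^b_\tau z-\frac{\mathbb E[F(x_\tau+h_\tau U_\tau z)-F(x_\tau)]}{h_\tau}\Big\|\le\frac{2\|z\|_1^2}R\le1.\tag{1}$$
Hence $\|L^b_\tau z\|\le\|U_\tau z\|+1$. For real $z$ with $\|z\|_\infty\le1$, round $Az$ to an integer vector. This gives $A\|L^b_\tau z\|\le A\|U_\tau z\|+2k+1$, and (a) follows.

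**Part (b).** The point $x_\alpha=x_\beta$ is within $2kRh_\tau/Q=h_\tau/R$ of $x_\tau$. So $\mathbb E\,\partial^i_\tau(x_\alpha)$ is within $2/R$ of $L^b_\tau e_i$. Next,
$$h_\tau U_\tau e_i=\frac Q2\,(h_\alpha U_\alpha e_i+h_\beta U_\beta e_i).$$
By telescoping, $\partial^i_\tau(x_\alpha)$ is therefore the average of the $Q$ vectors
$$\partial^i_\alpha(y_s),\quad\partial^i_\beta(y_s+h_\alpha U_\alpha e_i),\qquad\text{where } y_s=x_\alpha+\frac{2sh_\tau}QU_\tau e_i,\quad 0\le s<Q/2.$$
Each base point arises from $x_\alpha$ by shifting $\zeta_\tau$ by an element of $\Lambda_\tau$ of $\ell_1$ norm at most $h_\tau$, and possibly $\zeta_\alpha$ by $h_\alpha e_i$. So the expectations of these vectors are within $4/R$ of $L^b_\alpha e_i$ and $L^b_\beta e_i$, respectively. Summing over $i$ proves (b), because $6k/R\le\delta$.

**Part (c).** The vector $\bar F(b)=\mathbb EF(x_o)$ is within $kR$ of $F(U_ob)$. So for $z\in\{\pm1\}^k$ and $b\in\{0,\dots,W-1\}^k$,
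$$\|\bar F(b+Qz)-\bar F(b)\|\ge Q\|U_oz\|/D-2kR.$$
Split this difference into $Q$ steps and use (1):
$$\frac1Q\sum_{s=0}^{Q-1}\|L_o^{b+sz}z\|\ge\frac{\|U_oz\|}D-\frac{1+2k^2}R.$$
Now take $b$ uniform. Shifting $b$ by $sz$ changes its law by at most $kQ/W=1/(kR)$, and $0\le\|L_o^bz\|\le k$. Thus
$$\mathbb E_b\|L_o^bz\|\ge\|U_oz\|/D-(2+2k^2)/R\ge\|U_oz\|/D-\delta.$$
Average over $z=\xi$ and fix the best $b$. ∎

### 5.2 Proof of Theorem 2.1

We use Pisier's bound on the Rademacher projection [Pis89, Chapter 2]. If $\dim Y=m$, $y:\{\pm1\}^k\to Y$, and $\hat y_i=\mathbb E_\omega[\omega_iy(\omega)]$, then for uniform $\xi\in\{\pm1\}^k$,
$$\mathbb E_\xi\Big\|\sum_i\xi_i\hat y_i\Big\|\le C\log(1+m)\max_\omega\|y(\omega)\|.\tag{2}$$

Let $Z=L_1(\{\pm1\}^k)$ with the uniform probability measure. The nodes of $\mathcal T$ are the sign strings $\tau$ of length at most $k$, and the children of $\tau$ are its two one-letter extensions. Put
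$$(U_\tau z)(\omega)=2^{|\tau|}\,\langle z,\omega\rangle\,\mathbf 1[\omega\text{ begins with }\tau].$$
This is a splitting tree. Lemma 5.1 with $\delta=1/(k+3)$ gives a set $X$ with $\log|X|\le Ck^2\log k$. Suppose $X$ embeds with distortion $D$ into a space $Y$ of dimension $m$. Let $L_\tau$ be the maps from the lemma, for uniform $\xi$.

At a leaf $\omega$, set $y(\omega)=L_\omega(\omega/k)$. Since $\|U_\omega(\omega/k)\|=1$, property (a) gives $\|y(\omega)\|\le2$. For $z\in\{\pm1\}^k$, the vector $z-\langle z,\omega\rangle\omega/k$ lies in the kernel of $U_\omega$ and has $\ell_\infty$ norm at most $2$. So (a) also gives
$$\|L_\omega z-\langle z,\omega\rangle y(\omega)\|\le2\delta.$$
Applying (b) on each of the $k$ levels gives $\|L_oz-\mathbb E_\omega L_\omega z\|\le k\delta$. Hence
$$\Big\|L_oz-\sum_iz_i\hat y_i\Big\|\le(k+2)\delta.$$
By Khintchine's inequality, $\|U_oz\|\ge\sqrt{k/2}$. Now (c) and (2) give
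$$\sqrt{k/2}\,/D\le2C\log(1+m)+1.$$
Choosing $k=\lfloor c\sqrt{\log n/\log\log n}\rfloor$ ensures $|X|\le n$ and finishes the proof. ∎

### 5.3 Proof of Theorem 2.4

Let $N$ be the largest power of two with $N^{1/p}\le\sqrt{k/p}/(20D)$. We will construct a set with $\log|X|\le C_pk\log k$ that needs $cN/D^2$ dimensions. Taking $k=\lfloor c_p\log n/\log\log n\rfloor$ then proves the theorem. We may assume that such an $N\ge2$ exists, since otherwise the claimed bound is trivial. In particular, $D\le\sqrt k$.

**The point set.** Pick independent uniform $\omega_1,\dots,\omega_N\in\{\pm1\}^k$, and define $U:\mathbb R^k\to\ell_p^N$ by $(Uz)_j=\langle\omega_j,z\rangle/k$. Then $(U\omega_j)_j=1$. Let $\gamma_j=\|U\omega_j-e_j\|_p$. Khintchine's inequality gives
$$\mathbb E\gamma_j\le N^{1/p}\sqrt{p/k}\le1/(20D).$$
Chevet's inequality and the comparison of signs with Gaussians [LT91] give $\mathbb E\|U\|_{2\to p}\le C(\sqrt k+\sqrt p\,N^{1/p})/k$. By Markov's inequality we can fix the $\omega_j$ so that
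$$\frac1N\sum_j\gamma_j\le\frac3{20D},\qquad\|Uz\|_p\le\frac{C\|z\|_2}{\sqrt k}\quad\text{for all }z.$$

Let $\sigma\in\{\pm1\}^N$ range over the rows of a Hadamard matrix. The root carries $U$ and has one pair of children for each $\sigma$, with
$$(U_{\sigma,\pm}z)_j=2\,(Uz)_j\,\mathbf 1[\sigma_j=\pm1].$$
This is a splitting tree of depth one, since $2N^{1/p}\le k$. Lemma 5.1 with $\delta=1/(20Dk)$ gives a set $X$ with $\log|X|\le C_pk\log k$.

**The rank bound.** Suppose $X$ embeds with distortion $D$ into $Y$, and take the maps of the lemma for $\xi=\omega_j$ with $j$ uniform. Let $\varphi_j\in Y^*$ have norm one and satisfy $\varphi_j(L_o\omega_j)=\|L_o\omega_j\|$. Put $M_\sigma=(L_{\sigma,+}-L_{\sigma,-})/2$ and define the $N\times N$ matrix
$$B_{ij}=\varphi_i\big(\mathbb E_\sigma[\sigma_jM_\sigma\omega_j]\big).$$
Its rank is at most $\dim Y$.

We first bound the trace. We have $\sigma_jM_\sigma=(L_{\sigma,+}+L_{\sigma,-})/2-L_{\sigma,-\sigma_j}$. The vector $U_{\sigma,-\sigma_j}\omega_j$ vanishes at coordinate $j$, so its norm is at most $2\gamma_j$. By (a) and (b),
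$$B_{jj}\ge\|L_o\omega_j\|-2\gamma_j-2\delta.$$
Since $\|U\omega_j\|_p\ge1$, property (c) yields $\operatorname{tr}B\ge N/(2D)$.

Next we bound the Frobenius norm. Fix $i$ and let $b_\sigma=M_\sigma^*\varphi_i\in\mathbb R^k$. By (a), $\|b_\sigma\|_2\le C/\sqrt k$. The functions $\sigma\mapsto\sigma_j$ are orthonormal, so
$$\sum_jB_{ij}^2\le k\sum_j\|\mathbb E_\sigma[\sigma_jb_\sigma]\|_2^2\le k\,\mathbb E_\sigma\|b_\sigma\|_2^2\le C.$$
Therefore $\dim Y\ge\operatorname{rank}B\ge(\operatorname{tr}B)^2/\|B\|_F^2\ge cN/D^2$. ∎

## 6 Upper Bounds for $1<p<\infty$

Let $(X,\rho)$ be an $n$-point metric space. Let $E$ be the set of pairs of distinct points, each with a fixed orientation. For a scalar or vector function $f$ on $X$ and $e=(x,y)\in E$, write
$$\nabla f(e)=\frac{f(x)-f(y)}{\rho(x,y)}.$$
Let $V\subset\mathbb R^E$ be the space of gradients of scalar functions.

**Lemma 6.1.** Let $G$ map $X$ to a Hilbert space, and let $(u_a)_{a\in E}$ be vectors in that space. Suppose that $K\ge1$, $\varepsilon\le1/4$, and for all $a,e\in E$,
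$$\|u_a\|\,\|\nabla G(e)\|\le K,\qquad|\langle u_a,\nabla G(e)\rangle|\le1+\varepsilon,\qquad\langle u_e,\nabla G(e)\rangle\ge1-\varepsilon.$$
Then $X$ embeds with distortion $1+O(\varepsilon)$ into a normed space of dimension $O(K^2\varepsilon^{-2}\log n)$.

*Proof.* The JL lemma with accuracy $c\varepsilon/K$, together with polarization, gives a linear map $J$ into the stated dimension that preserves every $\langle u_a,\nabla G(e)\rangle$ up to an additive $\varepsilon$. Equip the target with the seminorm $\|y\|=\max_a|\langle Ju_a,y\rangle|$ and divide out its kernel. Then $1-2\varepsilon\le\|J\nabla G(e)\|\le1+2\varepsilon$ for every $e$, so $J\circ G$ is the required embedding. ∎

### 6.1 The projection onto gradients

**Lemma 6.2.** For every strictly positive probability vector $\mu$ on $E$, there is a probability vector $w\ge\mu/2$ such that the orthogonal projection $\Pi$ of $L_2(w)$ onto $V$ satisfies
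$$\|\Pi\|_{L_q(w)\to L_q(w)}\le C_q\sqrt{\log n}\qquad\text{for all }1<q<\infty.$$

We use two theorems of Stein [Ste70, Chapters III and IV]. If $P_t=e^{-t\Delta}$ is a symmetric Markov semigroup and $1<q<\infty$, then
$$\Big\|\sup_{t>0}|P_tg|\Big\|_q\le C_q\|g\|_q,\qquad\Big\|\Big(\int_0^\infty t\,|\Delta P_tg|^2\,dt\Big)^{1/2}\Big\|_q\le C_q\|g\|_q,\tag{3}$$
with $C_q$ depending only on $q$.

*Proof.* Given a positive probability vector $w$, define the probability $\pi(x)=\frac12\sum_{e\ni x}w_e$ on $X$. View $\nabla$ as an operator from $L_2(\pi)$ to $L_2(w)$, and let $\Delta=\nabla^*\nabla$. Explicitly,
$$\Delta f(x)=\frac1{\pi(x)}\sum_{y\neq x}\frac{w_{xy}}{\rho(x,y)^2}\,(f(x)-f(y)).$$
So $P_t=e^{-t\Delta}$ is a symmetric Markov semigroup. Let $\mathcal R=\nabla\Delta^{-1/2}$, defined to be zero on constants. It maps the mean-zero functions isometrically onto $V$, and hence $\Pi=\mathcal R\mathcal R^*$.

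**Part 1: $\|\mathcal R\|_{q\to q}\le C_q$ for $1<q\le2$ and every $w$.** Let $g\ge0$ and $\lambda>\|g\|_1$. Minimize
$$\tfrac12\langle u,\Delta^{1/2}u\rangle_\pi+\langle\lambda-g,u\rangle_\pi$$
over $u\ge0$. A minimizer exists, because the quadratic term controls the mean-zero part of $u$ and the condition $\lambda>\|g\|_1$ controls its mean. Put $g_0=g-\Delta^{1/2}u$ and $S=\{u>0\}$. The optimality conditions say that $g_0\le\lambda$, with equality on $S$.

The off-diagonal entries of $\Delta^{1/2}=c\int_0^\infty(I-P_t)t^{-3/2}dt$ are non-positive, so $g_0\ge g\ge0$ outside $S$. Thus $0\le g_0\le\lambda$ and $\|g_0\|_1=\|g\|_1$. It follows that $\pi(S)\le\|g\|_1/\lambda$.

Now $\mathcal Rg=\mathcal Rg_0+\nabla u$, and $\nabla u$ vanishes on pairs that avoid $S$. Therefore
$$w\{|\mathcal Rg|>\lambda\}\le2\pi(S)+\|g_0\|_2^2/\lambda^2\le3\|g\|_1/\lambda.$$
This bound is trivial for $\lambda\le\|g\|_1$. Splitting a general $g$ into positive and negative parts shows that $\mathcal R$ has weak type $(1,1)$. Marcinkiewicz interpolation with the $L_2$ bound finishes this part.

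**Part 2: choosing $w$.** Let $h_t^v$ be the heat kernel, so that $P_tg(x)=\sum_v\pi(v)h_t^v(x)g(v)$. For $e=(x,y)$ put
$$I_t(e)=\sum_v\pi(v)\frac{|\nabla h_t^v(e)|^2}{(h_t^v(x)+h_t^v(y))/2},\qquad J_e(w)=\int_0^\infty I_t(e)\,dt>0.$$
The inequality $2(a-b)^2/(a+b)\le(a-b)(\log a-\log b)$ gives
$$\sum_ew_eI_t(e)\le\sum_v\pi(v)\langle\nabla h_t^v,\nabla\log h_t^v\rangle_w=-\frac d{dt}\sum_v\pi(v)\langle h^v_t,\log h^v_t\rangle_\pi.$$
The last sum equals the entropy of $\pi$ at $t=0$ and tends to $0$ as $t\to\infty$. Hence $\sum_ew_eJ_e(w)\le\log n$.

Consider the compact convex set of probability vectors $w\ge\mu/2$. On this set $I_t(e)\le4/\rho(x,y)^2$, and $I_t(e)$ decays exponentially in $t$, uniformly in $w$. So $J_e$ is continuous there. By Brouwer's theorem, the map
$$w_e\longmapsto\frac{\mu_e}2+\frac{w_eJ_e(w)}{2\sum_fw_fJ_f(w)}$$
has a fixed point $w$. At this point $J_e(w)\le2\log n$ for every $e$.

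**Part 3: $\|\mathcal R\|_{q\to q}\le C_q\sqrt{\log n}$ for $q>2$.** Put $g_t=t^{1/2}\Delta P_tg$. By the spectral theorem, $\mathcal Rg=c\int_0^\infty\nabla P_tg_t\,dt$. Apply Cauchy–Schwarz in $(v,t)$. For $e=(x,y)$ this gives
$$|\mathcal Rg(e)|^2\le c^2J_e(w)\,\frac{\Gamma(x)+\Gamma(y)}2,\qquad\text{where }\Gamma=\int_0^\infty P_t(g_t^2)\,dt.$$
By convexity, $\|\mathcal Rg\|_q^2\le C\log n\,\|\Gamma\|_{L_{q/2}(\pi)}$. For $\psi\ge0$ of norm one in the dual of $L_{q/2}(\pi)$, Hölder's inequality and (3) give
$$\langle\Gamma,\psi\rangle=\int_0^\infty\langle g_t^2,P_t\psi\rangle\,dt\le\Big\langle\int_0^\infty g_t^2\,dt,\ \sup_tP_t\psi\Big\rangle\le C_q\|g\|_q^2.$$

Finally, for $q>2$ we have $\|\Pi\|_{q\to q}\le\|\mathcal R\|_{q\to q}\|\mathcal R\|_{q'\to q'}\le C_q\sqrt{\log n}$. The case $q<2$ follows because $\Pi$ is self-adjoint. ∎

### 6.2 Proof of Theorem 2.3

The case $p=2$ is the JL lemma. Otherwise, choose $q\in(1,\infty)$ with $p$ strictly between $2$ and $q$, and define $\theta$ by $1/p=\theta/2+(1-\theta)/q$. Taking $q$ large if $p>2$, or close to $1$ if $p<2$, we can ensure that $1/\theta\le\max(p,p')/2+\eta$.

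Let $X\subset\ell_p^d$, and let $v_i\in V$ be the gradient of the $i$th coordinate. For each $e$, the vector $v(e)=(v_i(e))_i$ has $\ell_p$ norm one. For $a\in E$, choose a unit vector $s_a\in\ell_{p'}^d$ with $\langle s_a,v(a)\rangle=1$, and set $M(a,e)=\langle s_a,v(e)\rangle$. Then $|M(a,e)|\le1$ and $M(e,e)=1$.

Let $\mathcal K$ be the set of matrices $(\langle u_a,\nabla G(e)\rangle)_{a,e}$, where $u$ and $G$ are Hilbert-valued with all $\|u_a\|\le1$ and all $\|\nabla G(e)\|\le1$. This set is compact and symmetric, and taking direct sums shows that it is convex.

We claim that $M$ is within $\varepsilon$, entrywise, of $K\mathcal K$, where
$$K=C_{p,q}\big(\sqrt{\log n}/\varepsilon\big)^{1/\theta-1}.$$
Lemma 6.1 then gives dimension $O_{p,q}((\log n/\varepsilon^2)^{1/\theta})$, and rescaling $\varepsilon$ proves the theorem.

**Separation.** If the claim fails, there is a matrix $A$ with $\sum_{a,e}|A(a,e)|=1$ such that
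$$t:=\langle A,M\rangle>\varepsilon\qquad\text{and}\qquad\langle A,M'\rangle\le t/K\quad\text{for all }M'\in\mathcal K.$$
So for all Hilbert-valued $u$ and $G$,
$$\sum_{a,e}A(a,e)\langle u_a,\nabla G(e)\rangle\le\frac t{2K}\Big(\max_a\|u_a\|^2+\max_e\|\nabla G(e)\|^2\Big).$$
The left side and the squared norms are linear in the Gram matrix of $(u,G)$, which ranges over a convex cone. By the minimax theorem, the two maxima can be replaced by averages with respect to fixed probability vectors $\sigma'$ and $\mu'$. Specializing to scalars and rescaling, we get
$$\sum_{a,e}A(a,e)\,u_af_e\le\frac tK\|u\|_{L_2(\sigma')}\|f\|_{L_2(\mu')}\qquad(u\in\mathbb R^E,\ f\in V).\tag{4}$$

**Interpolation.** Let $\sigma$ be the average of three probability vectors: $\sigma'$, the row sums of $|A|$, and the uniform vector. Define $\mu$ in the same way from $\mu'$ and the column sums. Take $w\ge\mu/2$ and $\Pi$ from Lemma 6.2, and define
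$$(Tf)(a)=\frac1{\sigma_a}\sum_eA(a,e)f_e.$$
As a map $L_r(w)\to L_r(\sigma)$, the operator $T$ has norm at most $6$ for $r=1$ and $r=\infty$, and hence for all $r$. So $\|T\Pi\|_{q\to q}\le C_q\sqrt{\log n}$. Since $\sigma'\le3\sigma$ and $\mu'\le6w$, inequality (4) gives $\|T\Pi\|_{2\to2}\le5t/K$. By the Riesz–Thorin theorem,
$$\|T\Pi\|_{p\to p}\le C_q\,(t/K)^\theta(\log n)^{(1-\theta)/2}.$$

On the other hand, $\Pi v_i=v_i$ and $\sum_i\|v_i\|_{L_p(w)}^p=1$. Hölder's inequality gives
$$t=\sum_a\sigma_a\big\langle s_a,(T\Pi v_i(a))_i\big\rangle\le\Big(\sum_i\|T\Pi v_i\|^p_{L_p(\sigma)}\Big)^{1/p}\le\|T\Pi\|_{p\to p}.$$
Together these inequalities give $K\le C_q^{1/\theta}(\sqrt{\log n}/t)^{1/\theta-1}$. Since $t>\varepsilon$, this is a contradiction once $C_{p,q}$ is large enough. ∎

## 7 Upper Bounds for Subsets of $\ell_1$

By the cut representation of $\ell_1$ metrics, we may assume that the points are $\{0,1\}$-valued functions on a finite weighted set $\Omega$. Then $\rho(x,y)=\|x-y\|_1=\|x-y\|_2^2$. Fix a small $\varepsilon\le1/4$. We first treat a single scale.

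**Lemma 7.1.** There is a number $K$ with $\log K=O_\varepsilon(\log n\cdot\log\log\log n/\log\log n)$ such that the following holds. For every such set $X$ of at most $n$ points and every $\lambda>0$, there is a map $\Phi$ from $X$ to the $[0,1]$-valued functions on $\Omega$ with

(i) $\|\Phi(x)-x\|_1\le\varepsilon\lambda$;

(ii) $\|\Phi(x)-\Phi(y)\|_1\le(1+C\varepsilon)\rho(x,y)$;

(iii) $\|\Phi(x)-\Phi(y)\|_2\le K\lambda^{-1/2}\rho(x,y)$.

*Proof.* Rescaling the weights, we may assume $\lambda=1$. Let $N=\lceil\sqrt{\log n}\rceil$, so that $\log N\ge3$ for large $n$, and let $J=\lceil\log n/(\varepsilon\log N)\rceil$. For $1\le j\le J$, define radii by
$$R_1=\varepsilon,\qquad s_j=R_j/\log N,\qquad t_j=\varepsilon s_j,\qquad R_{j+1}=t_j/5.$$

**Part 1: nets.** Balls are taken in $X$. Call $j$ *good* for $x$ if $|B(x,5R_j)|\le N|B(x,t_j)|$. The ratios of these ball sizes telescope, so at most $\log n/\log N\le\varepsilon J$ indices are bad for $x$.

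Among the points for which $j$ is good, choose a maximal set $Z_j$ with pairwise distances greater than $2t_j$. Every ball of radius $2R_j$ contains at most $N$ points of $Z_j$. Indeed, let $z_0$ be the one whose $t_j$-ball is smallest. The $t_j$-balls around all these points are disjoint and lie in $B(z_0,5R_j)$, which has at most $N|B(z_0,t_j)|$ elements.

**Part 2: local operators.** For $z\in Z_j$, partition $\Omega$ into at most $2^N$ cells according to the values of the functions in $Z_j\cap B(z,2R_j)$. Let $T_{j,z}$ average a function over each cell of weight at least $2^{-N}t_j$, and set it to zero on the other cells. Then
$$\|T_{j,z}\|_{1\to1}\le1,\qquad\|T_{j,z}\|_{1\to2}\le(2^N/t_j)^{1/2},$$
and $T_{j,z}$ moves each point of $Z_j\cap B(z,2R_j)$ by at most $t_j$ in $L_1$.

Suppose $\rho(x,Z_j)\le s_j$ and $\rho(x,z)\le R_j$. The point of $Z_j$ nearest to $x$ lies in $B(z,2R_j)$, so
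$$\|T_{j,z}x-x\|_1\le2\rho(x,Z_j)+t_j\le\begin{cases}5\varepsilon s_j&\text{if $j$ is good for $x$,}\\3s_j&\text{in any case.}\end{cases}\tag{5}$$

**Part 3: a partition of unity.** When $\rho(x,Z_j)\le s_j$, let $q_j(x)$ be the probability vector on $Z_j$ proportional to
$$\kappa_z(x)=\big(e^{-\rho(x,z)/s_j}-1/N\big)_+.$$
Note that $\kappa_z(x)=0$ if $\rho(x,z)\ge R_j$, and that $\sum_z\kappa_z(x)\ge1/4$. If $\rho=\rho(x,y)\le s_j$, then
$$|\kappa_z(x)-\kappa_z(y)|\le2(\rho/s_j)(\kappa_z(x)+1/N),$$
and at most $N$ of these differences are non-zero. Hence $\|q_j(x)-q_j(y)\|_1\le20\rho/s_j$ whenever both vectors are defined. This bound is trivial for $\rho>s_j$.

Next, put
$$\chi_j(x)=\big(1-\rho(x,Z_j)/s_j\big)_+,\qquad S_j=\min\Big(1,\frac4J\sum_{i\le j}\chi_i\Big),\qquad w_j=S_j-S_{j-1}.$$
Here $\chi_j=0$ if $Z_j$ is empty. We have $\chi_j(x)\ge1/2$ for every good $j$, so $\sum_jw_j(x)=1$. Also $0\le w_j\le4\chi_j/J$. Since the $s_i$ decrease geometrically, $w_j$ is $16/(Js_j)$-Lipschitz.

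So the numbers $a_{j,z}(x)=w_j(x)\,q_j(x)_z$, taken to be zero when $w_j(x)=0$, form a probability vector, and
$$\sum_{z\in Z_j}|a_{j,z}(x)-a_{j,z}(y)|\le\frac{C\rho(x,y)}{Js_j}.\tag{6}$$

**Part 4: gluing.** Write $\alpha=(j,z)$ and define $\Phi(x)=\sum_\alpha a_\alpha(x)T_\alpha x$. Estimate (5) applies whenever $a_\alpha(x)>0$. This gives (i), since $3s_1\le\varepsilon$.

Fix $x,y$ at distance $\rho$. Let $b_\alpha=\min(a_\alpha(x),a_\alpha(y))$ and $\beta=1-\sum_\alpha b_\alpha$. Then
$$\begin{aligned}\Phi(x)-\Phi(y)={}&\sum_\alpha b_\alpha T_\alpha(x-y)+\beta(x-y)\\&+\sum_\alpha(a_\alpha(x)-b_\alpha)(T_\alpha x-x)-\sum_\alpha(a_\alpha(y)-b_\alpha)(T_\alpha y-y).\end{aligned}$$
The first line has $L_1$ norm at most $\rho$. By (5) and (6), each sum in the second line has $L_1$ norm at most $(C\rho/J)(5\varepsilon\cdot J+3\cdot\varepsilon J)$. This proves (ii).

For (iii), note that $\beta\le\min(1,C\rho/s_J)$ by (6). In $L_2$, the first sum has norm at most $(2^N/t_J)^{1/2}\rho$. The next term has norm $\beta\sqrt\rho\le\sqrt{\beta\rho}\le C\rho/\sqrt{s_J}$. Each of the last two sums has norm at most $\beta$, because the functions $T_\alpha x-x$ and $T_\alpha y-y$ that occur are bounded by $1$ in both $L_1$ and $L_\infty$. So we can take $K=C2^N/t_J$, and $\log K=O(N+J\log(\varepsilon^{-1}\log N))$ as required. ∎

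*Proof of Theorem 2.2.* Let $\lambda$ range over the integer powers of two for which some distance lies in $[\lambda,2\lambda)$. For each $\lambda$, set to zero all coordinates $\omega\in\Omega$ at which some two points at distance at most $\varepsilon\lambda/n^2$ differ. These coordinates have total weight at most $\varepsilon\lambda$.

Apply Lemma 7.1 to the resulting set. We obtain a map $\Phi_\lambda$ on $X$ that satisfies (ii), (iii) and $\|\Phi_\lambda(x)-x\|_1\le2\varepsilon\lambda$. It also identifies points at distance at most $\varepsilon\lambda/n^2$.

Define $G(x)=\bigoplus_\lambda\sqrt\lambda\,\Phi_\lambda(x)$ in the Hilbert sum of copies of $L_2(\Omega)$. For a pair at distance $\rho$, the contributions to $\|G(x)-G(y)\|^2$ are as follows.

- A scale $\lambda\le\rho$ contributes at most $\lambda\|\Phi_\lambda(x)-\Phi_\lambda(y)\|_1\le C\lambda\rho$.
- A scale $\rho<\lambda<n^2\rho/\varepsilon$ contributes at most $K^2\rho^2$.
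- Larger scales contribute nothing.

Thus $G$ is $CK\sqrt{\log(n/\varepsilon)}$-Lipschitz.

For a pair $a=(x,y)$ with $\rho(x,y)\in[\lambda,2\lambda)$, let $u_a$ be $(x-y)/\sqrt\lambda$ in block $\lambda$ and zero elsewhere. Then $\|u_a\|\le\sqrt2$ and
$$\langle u_a,\nabla G(e)\rangle=\langle x-y,\nabla\Phi_\lambda(e)\rangle.$$
Since $\|x-y\|_\infty\le1$, this is at most $1+C\varepsilon$ in absolute value. For $e=a$ it is at least $1-4\varepsilon$. Apply Lemma 6.1 and rescale $\varepsilon$. ∎

## 8 Explicit Targets and Other Input Norms

### 8.1 Proof of Theorem 2.5

We keep the notation $V$ and $v_i$ from Section 6, and we may assume that $\varepsilon$ is small in terms of $p$. Any $m$ elements of $V$ are the coordinate gradients of a map $X\to\mathbb R^m$. By the weighted projection lemma of [OAI26], there is a projection $P$ of $\mathbb R^E$ onto $V$ whose absolute row sums are at most $H=4\log(2n)$.

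**Part (1).** We use the random gradient of [OAI26] and measure it in $\ell_1$. Let $Y=\sum_i\xi_iv_i$, where the $\xi_i$ are i.i.d. symmetric $p$-stable variables with $\mathbb E|\xi_i|=1$. Each $Y_e$ has the law of $\xi_1$. Clip the entries of $Y$ to $[-b,b]$ and apply $P$ to obtain $W\in V$. Since $PY=Y$,
$$|W_e|\le Hb,\qquad\mathbb E|W_e-Y_e|\le C_pHb^{1-p}.$$
Choose $b$ so that the last bound equals $\varepsilon$. Take $m=O(Hb\,\varepsilon^{-2}\log n)$ independent copies of $W$. By the Chernoff bound, with positive probability the average of $|W_e|$ over the copies is $1+O(\varepsilon)$ for every $e$. This is the required embedding into $\ell_1^m$.

**Part (2).** We first sparsify, and then hash by the birthday paradox as one does for sparse vectors [SWZ25].

*Sparsifying.* Let $\nu$ be the measure on $V$ obtained by giving the ray $\{rv_i:r>0\}$ the density $pr^{-p-1}dr$, for each $i$. Then $\nu\{|v_e|>u\}=u^{-p}$ for every $e$. Put $a=\varepsilon/H$ and $b=H/\varepsilon$. Define $g=g(v)$ by keeping only the entries of $v$ with $a<|v_e|\le b$ and then applying $P$. We have
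$$|g_e|\le B:=Hb,\qquad\int|g_e|\,d\nu\le s:=2Ha^{1-p}.$$
Since $Pv=v$,
$$|g_e-v_e|\le\varepsilon+\sum_f|P_{ef}|\,|v_f|\,\mathbf 1[|v_f|>b],$$
and the last sum has $\nu$-integral at most $2\varepsilon$. So the function $\phi_t(z)=(|z|-t)_+$ satisfies, for $t\in[1/2,2]$,
$$\int\phi_t(g_e)\,d\nu=\frac{t^{1-p}}{p-1}+O_p(\varepsilon).$$

*Hashing.* Let $\kappa=1/\lceil s^2/\varepsilon\rceil$. One bucket $W\in V$ is the sum of $g(v)$ over a Poisson process of intensity $\kappa\nu$. Only finitely many terms are non-zero.

For reals $z_j$ and $t\ge1/2$,
$$\Big|\phi_t\Big(\sum_jz_j\Big)-\sum_j\phi_t(z_j)\Big|\le4\sum_{i\ne j}|z_iz_j|.$$
To see this, let $S=\sum_j|z_j|$. The left side vanishes if $S\le1/2$, and it is always at most $2(S-\max_j|z_j|)$. The sum on the right is at least $S(S-\max_j|z_j|)$.

Collisions therefore contribute at most $4\kappa^2s^2\le4\kappa\varepsilon$ in expectation, so
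$$\mathbb E\phi_t(W_e)=\kappa\Big(\frac{t^{1-p}}{p-1}+O_p(\varepsilon)\Big).$$

*Concentration.* We have $0\le\phi_t(W_e)\le S_e$, where $S_e$ is the sum of $|g_e|$ over the process. Also $\mathbb Ee^{S_e/B}\le e^{2\kappa s/B}\le1+4\kappa s/B$, so $\mathbb ES_e^\ell\le4\,\ell!\,\kappa sB^{\ell-1}$ for every integer $\ell\geq1$.

Take $k=\lceil CsB\varepsilon^{-2}\log(n/\varepsilon)\rceil$ and $m=k/\kappa$ independent buckets $W^1,\dots,W^m$. Apply Bernstein's inequality for every $e$ and every $t$ in an $\varepsilon$-grid, and use monotonicity in $t$. With positive probability,
$$t+\frac1k\sum_{j=1}^m\phi_t(W^j_e)=t+\frac{t^{1-p}}{p-1}+O_p(\varepsilon)\qquad\text{for all }e\in E,\ t\in[1/2,2].$$
The left side is convex in $t$, and its minimum over $t\ge0$ is the top-$k$ norm of $(W_e^j)_j$. The function $t+t^{1-p}/(p-1)$ has a strict minimum, equal to $p'$, at $t=1$. So every top-$k$ norm is $p'+O_p(\varepsilon)$. Finally,
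$$m=O(s^3B\varepsilon^{-3}\log(n/\varepsilon))=O_p((\log n/\varepsilon)^{3p+3}).\qquad∎$$

### 8.2 Schatten norms and Banach lattices

**Theorem 8.1.** Let $Z=[Z_0,Z_1]_\theta$ be a complex interpolation space, where $Z_1$ is a Hilbert space and $0<\theta<1$. Every $n$-point subset of $Z$ embeds with distortion $1+\varepsilon$ into a normed space of dimension $O_\theta(\varepsilon^{-2/\theta}(\log n)^{2/\theta-1})$.

This covers the Schatten classes $S_p$ for $1<p<\infty$, $p\neq2$, with $\theta=2/\max(p,p')$.

*Proof.* Repeat Section 6.2, taking $v(e)\in Z$ to be the gradient of the inclusion and $s_a$ a real norming functional. The localization theorem of [GNS26] states that, for every positive $w$, the entrywise absolute value of $\Pi$ has norm at most $2\log n$ on $L_2(w)$. The entrywise absolute value of $T$ has norm at most $6$.

Hence $T\Pi$ has norm at most $12\log n$ on $Z_0$-valued $L_2$ functions, and at most $5t/K$ on $Z_1$-valued ones. Interpolation gives
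$$t\le\|T\Pi v\|_{L_2(\sigma;Z)}\le12(\log n)^{1-\theta}(t/K)^\theta.$$
So $K=C_\theta(\log n/\varepsilon)^{1/\theta-1}$ suffices in Lemma 6.1. ∎

**Corollary 8.2.** The $n$-point subsets of a Banach lattice embed with distortion $O(1)$ into normed spaces of dimension $(\log n)^{O(1)}$ if and only if the lattice does not contain the spaces $\ell_1^d$ uniformly.

*Proof.* Necessity follows from Theorem 2.1. Conversely, such a lattice is $r$-convex and $r'$-concave for some $r\in(1,2)$, and it can be renormed so that both constants are $1$ [LT79, Sections 1.d and 1.f]. Its complexification then has the form required in Theorem 8.1 [Pis79]. ∎

## References

- [Bal90] K. Ball. Isometric embedding in $\ell_p$-spaces. *European J. Combin.* 11, 1990.
- [BC05] B. Brinkman and M. Charikar. On the impossibility of dimension reduction in $\ell_1$. *J. ACM* 52, 2005.
- [Bou87] J. Bourgain. Remarks on the extension of Lipschitz maps defined on discrete sets and uniform homeomorphisms. *Lecture Notes in Math.* 1267, 1987.
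- [CJLL26] R. Chen, R. Jiang, B. Li and H.-Q. Li. The Coulhon–Duong conjecture for the Riesz transform on complete Riemannian manifolds. arXiv:2609.23503.
- [CS02] M. Charikar and A. Sahai. Dimension reduction in the $\ell_1$ norm. *FOCS*, 2002.
- [FJS91] T. Figiel, W. B. Johnson and G. Schechtman. Factorizations of natural embeddings of $\ell_p^n$ into $L_r$, II. *Pacific J. Math.* 150, 1991.
- [FRT04] J. Fakcharoenphol, S. Rao and K. Talwar. A tight bound on approximating arbitrary metrics by tree metrics. *J. Comput. System Sci.* 69, 2004.
- [GNS26] O. Gurel-Gurevich, A. Nachmias and S. Sachdeva. Preprint on localization of electrical flows, Theorem 1.3. The statement and proof are reproduced in [OAI26].
- [JL84] W. B. Johnson and J. Lindenstrauss. Extensions of Lipschitz mappings into a Hilbert space. *Contemp. Math.* 26, 1984.
- [LMN05] J. R. Lee, M. Mendel and A. Naor. Metric structures in $L_1$: dimension, snowflakes, and average distortion. *European J. Combin.* 26, 2005.
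- [LT79] J. Lindenstrauss and L. Tzafriri. *Classical Banach Spaces II*. Springer, 1979.
- [LT91] M. Ledoux and M. Talagrand. *Probability in Banach Spaces*. Springer, 1991.
- [Mat96] J. Matoušek. On the distortion required for embedding finite metric spaces into normed spaces. *Israel J. Math.* 93, 1996.
- [Mat03] J. Matoušek, editor. *Open problems on embeddings of finite metric spaces*.
- [Nao17] A. Naor. A spectral gap precludes low-dimensional embeddings. *SoCG*, 2017. Numbering as in arXiv:1611.08861.
- [NR26] A. Naor and K. Ren. A threshold phenomenon for embeddings of Euclidean snowflakes and impossibility of dimension reduction. arXiv:2609.01079.
- [OAI26] OpenAI. Subpolynomial dimension reduction in $L_p$. Preprint, github.com/openai/math, September 2026.
- [OSS26] Y. Ouyang, D. Spector and C. B. Stockdale. A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform on $\mathbb R^n$. arXiv:2608.18068.
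- [Pis79] G. Pisier. Some applications of the complex interpolation method to Banach lattices. *J. Analyse Math.* 35, 1979.
- [Pis89] G. Pisier. *The Volume of Convex Bodies and Banach Space Geometry*. Cambridge, 1989.
- [Pis10] G. Pisier. Complex interpolation between Hilbert, Banach and operator spaces. *Mem. Amer. Math. Soc.* 208, 2010.
- [Ste70] E. M. Stein. *Topics in Harmonic Analysis Related to the Littlewood–Paley Theory*. Princeton, 1970.
- [SWZ25] S. Silwal, D. P. Woodruff and Q. Zhang. Beyond worst-case dimensionality reduction for sparse vectors. arXiv:2502.19865.
- [Wan26] Z. Wang. Endpoint Riesz transforms on normalized graphs. arXiv:2609.28531.
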